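\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma1}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CN}{{\mathcal N}}
\newcommand{\CS}{{\mathcal S}}
\newcommand{\CY}{{\mathcal Y}}
\newcommand{\OG}{\mathrm{OG6}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Pic}{\operatorname{Pic}}
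\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dto}{\dashrightarrow}

\title{A characterization of O'Grady's sixfolds\\ via Lagrangian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
It is proven that an irreducible symplectic sixfold with two rational
Lagrangian fibrations over $\PP^3$, one of which induces a polarization
of type $(1,2,2)$ on the fibers of the other, is a deformation of
O'Grady's sixfold. The general such manifold is reconstructed
birationally from a vector in an explicit $5$-dimensional space of
cubic forms. As an application, the SYZ conjecture implies that every
irreducible symplectic manifold homeomorphic to O'Grady's sixfold is
deformation equivalent to it.
\end{abstract}
\maketitle

\section*{Introduction}

Every new construction of a holomorphic symplectic variety raises the
question whether the variety is a deformation of a known one.
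Beauville--Donagi \cite{BD} answered it for the variety of lines on a
cubic fourfold. Kuznetsov--Markushevich \cite{KM} produced closed
$2$-forms on moduli spaces of sheaves by means of the Atiyah class.
Their main example is a tenfold with a Lagrangian fibration, and they
conjectured that it can be compactified to a deformation of O'Grady's
tenfold. This has since been confirmed, see \cite{LSV}, \cite{Vo2},
\cite{LPZ}. In these works the deformation type is found by using the
particular construction of the variety.

The classification problem asks for more: one wants to recognize the
deformation type of a manifold whose origin is unknown.
Markushevich \cite{Mk} did this for fourfolds fibered in compactified
Jacobians of curves of genus $2$. O'Grady \cite{OG2} conjectured that
the deformations of the Hilbert square of a K3 surface are recognized
by their second cohomology, and
Debarre--Huybrechts--Macr\`\i--Voisin \cite{DHMV} proved it.
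For O'Grady's sixfold \cite{OG1}, the Beauville form \cite{Ra}, the
Hodge numbers \cite{MRS}, the monodromy and the birational geometry
\cite{MR} are known, but we are not aware of a published recognition
theorem. Its deformations will be called manifolds of type $\OG$.

The objective of this paper is to give such a theorem. We prove the
following statement (Theorem \ref{main}).

\medskip
{\em Let $X$ be an irreducible symplectic sixfold with two rational
Lagrangian fibrations over $\PP^3$, of classes $l$ and $m$. If $m$
induces a polarization of type $(1,2,2)$ on the general fiber of the
first fibration, then $X$ is of type $\OG$.}
\medskip

Nothing is assumed about the Betti numbers, the Chern classes or the
singular fibers. Conversely, by \cite{MR} every manifold of type $\OG$
has a deformation satisfying these hypotheses. We then deduce a
topological characterization (Theorem \ref{top}).

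\medskip
{\em Let $X$ be an irreducible symplectic manifold homeomorphic to
O'Grady's sixfold. If the SYZ conjecture holds for the deformations of
$X$, then $X$ is of type $\OG$.}
\medskip

The first statement is unconditional. In the second one the SYZ
conjecture, in the form stated in Section \ref{stop}, is a hypothesis
which we do not prove here.

Let us describe the argument. The idea of working on a very general
deformation that keeps two isotropic classes algebraic is taken from
\cite{DHMV}. A general linear system of type $(1,2,2)$ has sixteen base
points, as was shown by Nagaraj--Ramanan \cite{NR}. Exactly one of its
members is singular at a given base point, and its tangent cone there is
a plane cubic. We show that the theta functions satisfy six differential
equations of the first order, and that these allow one to recover the
abelian threefold from the singular member, viewed as a point of
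$\PP^3$, together with the cubic. On a symplectic sixfold, the base
points sweep out Lagrangian threefolds. Comparing the two fibrations
along them, we find that the cubics of the fibers form a global section
of $\Sym^3T_{\PP^3}$. This section lies in a fixed vector space of
dimension $5$. The fibrations of type $\OG$ have four moduli, so they
fill a dense subset of the corresponding $\PP^4$. A theorem of
Koll\'ar--Laza--Sacc\`a--Voisin \cite{KLSV} then determines the
deformation type at the remaining points.

The paper is organized as follows. Section 1 lists the known results
that we use. Section 2 contains the reconstruction of an abelian
threefold from its cubic, and Section 3 computes the $5$-dimensional
space. In Section 4 we study the base loci on a sixfold with two
fibrations. The two theorems are proved in Sections 5 and 6.

\section{Preliminaries}

\subsection{Notation and conventions}
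We work over $\CC$, and $\PP(W)$ is the space of lines in $W$.
An irreducible symplectic manifold $X$ is a simply connected compact
K\"ahler manifold with $H^0(\Omega_X^2)$ spanned by a symplectic form
$\sigma$. We denote by $q$ its Beauville form. A {\em model} of $X$ is
an irreducible symplectic manifold birational to $X$. Models are
isomorphic in codimension one and deformation equivalent, and $X$ is
projective if $q$ takes a positive value on $\NS(X)$ \cite{Hu}.
We identify the line bundles on different models. An {\em inversion} of
an abelian variety, or of a torsor under it, is a map $a\mapsto c-a$.

\subsection{Lagrangian fibrations}\label{pfib}
A class $l$ on a sixfold {\em defines a rational Lagrangian fibration}
if some model $X$ has a Lagrangian fibration $f:X\to\PP^3$ with connected
fibers and $l=c_1(f^*\CO(1))$. Such a morphism is flat \cite{Mat1}, and
it extends to the small deformations of $X$ on which $l$ stays of type
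$(1,1)$ \cite{Mat2}. A smooth fiber $A=f^{-1}(b)$ is a torsor under an
abelian threefold, whose Lie algebra is identified by $\sigma$ with
$T^*_b\PP^3$.

The restriction $H^2(X,\QQ)\to H^2(A,\QQ)$ has rank one and kernel
$l^\perp$ \cite{Vo1}, \cite{Mat2}. By the global invariant cycle theorem
and the hard Lefschetz theorem, the monodromy invariants in
$H^2(A,\QQ)$ and in $H^4(A,\QQ)$ are therefore one-dimensional.

\subsection{Divisors}\label{pdiv}
Let $X$ be projective. A prime divisor $D$ is {\em exceptional} if
$q(D)<0$. In this case a dense open subset of $D$ is fibered in complete
curves of class
\begin{equation}\label{ruling}
-2q(D,\,\cdot\,)/q(D)\ \in\ H^2(X,\ZZ)^\vee ,
\end{equation}
whose components are smooth and rational (\cite{Dr}, \cite[Sect.~6]{Mar}).

We call a class {\em movable} if it lies in the closed positive cone and
is nonnegative on all exceptional divisors. A movable line bundle $N$
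with $q(N)>0$ is big and nef on some model \cite{MZ}, so that
$h^0(N)=\chi(N)$. If $X$ has no exceptional divisor, then every parallel
transport operator $H^2(X',\ZZ)\to H^2(X,\ZZ)$ which is a Hodge isometry
is induced by a birational map (\cite{Ve}, \cite[Sect.~5]{Mar}).

\subsection{Degenerations}\label{pdeg}
Let $\CY\to T$ be a projective family over a smooth pointed curve, whose
general fiber is an irreducible symplectic manifold. If a component of
the special fiber is not uniruled, then after a finite base change $\CY$
is bimeromorphic, near the special fiber, to a smooth family of
irreducible symplectic manifolds \cite{KLSV}. In particular, if a
component of multiplicity one is birational to an irreducible symplectic
manifold $X$, then $X$ is deformation equivalent to the general fiber.

\subsection{O'Grady's sixfolds}\label{pog}
For a manifold $Y$ of type $\OG$ we have
\begin{equation}\label{numerics}
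H^2(Y,\ZZ)\cong U^3\oplus\langle-2\rangle^2,\qquad
\int\alpha^6=60\,q(\alpha)^3,\qquad
\chi(N)=4\binom{q(N)/2+3}{3},
\end{equation}
where $U$ is the hyperbolic plane \cite{Ra}, \cite{RO}. The following
facts are proved in \cite{MR}. The primitive isotropic classes form, up
to sign, one monodromy orbit. Exceptional divisors have divisibility
$2$. A primitive isotropic movable class defines a rational Lagrangian
fibration, with polarization type $(1,2,2)$.

A {\em hyperbolic pair} is a pair of integral classes with $q(l)=q(m)=0$
and $q(l,m)=1$. It satisfies $\int l^3m^3=24$. If $\NS(Y)$ is generated
by a hyperbolic pair with $l+m$ in the positive cone, then $Y$ has no
exceptional divisors. Hence both $l$ and $m$ define rational Lagrangian
fibrations, and $m$ has type $(1,2,2)$ on the fibers of the first one.
Such manifolds have four moduli.

\begin{lemma1}\label{w}
For every hyperbolic pair on $Y$ there is $w\in H^4(Y,\ZZ)$ with
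$\int l^3mw=6$.
\end{lemma1}
\begin{proof}
By monodromy, it suffices to treat one class $l$. Let $(J,\Theta)$ be a
general principally polarized abelian surface. Take for $Y$ the
symplectic resolution of an Albanese fiber of the moduli space of
sheaves with Mukai vector $(0,2\Theta,-2)$, with its support map
$Y\to|2\Theta|$ \cite{Ra}. Over a smooth curve $C$, the fiber $A$ is a
fiber of the sum map $\Pic^2(C)\to J$.

The involution $-1$ acts freely on a general $C$, with quotient a curve
$Q$ of genus $3$. The sheaves $\CO_C([p]+[-p])$ are parametrized by a
fourfold birational to a $\PP^2$-bundle over the Kummer surface. So they
lie in one Albanese fiber, which we choose. Let $w$ be the pushforward
of the class of this fourfold. The pullback map $\Pic^1(Q)\to A$ has
degree $2$ and takes $\Theta_C|_A$ to $2\Theta_Q$. Thus $\Theta_C|_A$
and $m|_A$ both have cube $24$, and they are equal by \ref{pfib}. Hence
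$\int l^3mw=2\Theta_Q\cdot Q=6$.
\end{proof}

\subsection{The Heisenberg group}\label{pheis}
Fix a vector space $W$ with basis $e_0,\dots,e_3$, and put
$$V=W^\vee,\qquad P=\PP(W),\qquad \check P=\PP(V).$$
We use the same letter for a point $b\in P$ and for a vector representing
it. The cotangent space $T^*_bP$ consists of the tensors $b\otimes z$
with $z\in b^\perp\subset V$.

Let $K\cong(\ZZ/2)^4$ be the subgroup of $\mathrm{PGL}(W)$ generated by
the double transpositions of the $e_j$ and the changes of two signs. It
is the projective image of the theta group of type $(1,2,2)$. We recall
some classical facts \cite{Hud}, \cite{BN}. The normalizer of $K$ is
finite, with quotient $\mathrm{Sp}_4(\mathbb F_2)\cong S_6$, and it
permutes transitively the nontrivial characters of $K$. The $K$-invariant
quartics form an irreducible $5$-dimensional representation of the
normalizer, and they have no common zero. The eigenvectors of $K$ in
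$\wedge^2W$ are Klein's six forms
$$e_0\wedge e_1\pm e_2\wedge e_3,\qquad
e_0\wedge e_2\pm e_1\wedge e_3,\qquad
e_0\wedge e_3\pm e_1\wedge e_2 .$$
We denote them by $\omega_1,\dots,\omega_6$ and view them as symplectic
forms on $V$.

For $b\in W$, define $v_i=v_i(b)\in b^\perp$ by
$\omega_i(v_i,\,\cdot\,)=b$. For the first two forms,
$v_i=(b_1,-b_0,\pm b_3,\mp b_2)$. Adding up the three pairs gives
\begin{equation}\label{fierz}
\sum_{i=1}^6\omega_i(z,u)\,v_i=2\bigl(b(u)z-b(z)u\bigr)
\qquad\text{for all }z,u\in V.
\end{equation}

\begin{lemma1}\label{six}
Consider the six points $[v_i]$ of the plane $\PP(b^\perp)$. No five of
them are collinear. They are distinct for $b$ outside a curve. No three
of them are collinear for $b$ in a dense open subset $P^\circ\subset P$.
\end{lemma1}
\begin{proof}
The $v_i$ are the images of an orthogonal basis of $\wedge^2V$ under
contraction with $b$. The kernel $\wedge^2b^\perp$ of the contraction is
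isotropic for the wedge pairing. Five collinear points would give a
$3$-dimensional isotropic subspace of a nondegenerate $5$-dimensional
space. The span of two basis vectors contains two isotropic lines, and
the span of three contains a conic of them. Each isotropic bivector is
annihilated by a line of points $b$. This proves the other two claims.
\end{proof}

\section{Abelian threefolds of type $(1,2,2)$}

Let $M$ be an ample line bundle on an abelian threefold $A$ with
$h^0(M)=4$. Its type is $(1,1,4)$ or $(1,2,2)$. The group $K(M)$ of
translations preserving $M$ acts faithfully on $|M|$, and the theta
group acts irreducibly on $H^0(M)$ \cite[Ch.~6]{BL}. By Schur's lemma,
$K(M)$ is its own centralizer in $\mathrm{PGL}(H^0(M))$. An {\em even
factor} of $(A,M)$ is a nonzero polarized direct factor of type
$(2,\dots,2)$. The count of base points in the next lemma is due to
\cite{NR} for general $A$.

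\begin{lemma}\label{base}
$(i)$ The type of $M$ is $(1,2,2)$ if and only if some inversion $\iota$
preserves $M$ and acts trivially on $|M|$. Such an inversion is unique.

$(ii)$ If the type is $(1,2,2)$ and there is no even factor, then the
base scheme of $|M|$ consists of $16$ reduced points. They form one orbit
of $K(M)$ and are fixed by $\iota$.
\end{lemma}
\begin{proof}
The inversions preserving $M$ form a coset of $K(M)$, and they act on
$K(M)$ by $-1$. So they centralize $K(M)$ exactly when the type is
$(1,2,2)$. In that case they act on $|M|$ as the elements of $K(M)$ do.
This proves $(i)$.

Lift $\iota$ to $M$ so that it acts trivially on $H^0(M)$. Each of the
$64$ fixed points contributes $\pm1/8$ to the holomorphic Lefschetz
formula, and the sum is $4$. So $\iota$ acts by $-1$ on the fibers of
$M$ at exactly $16$ fixed points. These are base points.

Let us show that the base locus is finite. There is an isogeny $J\to A$,
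with kernel $\{0,\eta\}$, on which $M$ becomes $2\Theta$ for a principal
polarization $\Theta$. Then $H^0(M)$ is an eigenspace of $\eta$ in
$H^0(2\Theta)$. Hence, if $a\in J$ lies over a base point, $a$ and
$a+\eta$ have the same image under the morphism given by $|2\Theta|$.
Write $J=\prod J_k$ with indecomposable factors. For a suitable origin,
this morphism separates the points of $\prod(J_k/\pm1)$
\cite[Sect.~4.8]{BL}. As there is no even factor, all the components
$\eta_k$ are nonzero. So $2a_k=\eta_k$ for all $k$, which leaves finitely
many points.

Three general members of $|M|$ now meet in a scheme of length $24$. Its
length at a base point is the multiplicity of the base ideal, which is
constant on the orbits of $K(M)$. Each orbit has $16$ points. So there is
one orbit, and the multiplicity is one.
\end{proof}

At a reduced isolated base point, the differential
$H^0(M)\to T^*A\otimes M$ is surjective. Thus exactly one member of $|M|$
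is singular there, and the exceptional plane of the blowup is mapped
linearly onto the corresponding plane.

\begin{definition}\label{marked}
A {\em marked threefold} consists of the following data:
\begin{enumerate}
\item[(a)] an abelian threefold $A$ with a line bundle $M$ of type
$(1,2,2)$, and an isomorphism $|M|\cong P$ which takes $K(M)$ to $K$;
\item[(b)] an origin $0\in A$, which is a reduced isolated base point
fixed by $\iota$, such that the member $b$ singular at $0$ lies in
$P^\circ$;
\item[(c)] a linear isomorphism $\lambda:T^*_bP\to T_0A$ such that the
map $g:A\dto\check P$ given by $|M|$ sends the tangent direction
$\lambda(b\otimes z)$ to $[z]$.
\end{enumerate}
\end{definition}

The data (a) and (b) determine $\lambda$ up to a scalar. Choose a
trivialization of $M$ near $0$ which is an eigenvector of $\iota$. It
lifts the map $z\mapsto g(\exp\lambda(b\otimes z))$ to an odd holomorphic
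germ $b^\perp\to V$, which we normalize as
$$y(z)=z+y_3(z)+y_5(z)+\cdots .$$
The germ is unique up to an even scalar factor with value $1$ at the
origin. Since $b(z)=0$, the formula
$$F(b\otimes z)=b(y_3(z))$$
defines an element $F\in\Sym^3T_bP$ which is independent of all choices.
We call it {\em the cubic} of the marked threefold. Replacing $\lambda$
by $c\lambda$ multiplies $F$ by $c^2$.

Write $\partial_i$ for the derivative in the direction $v_i=v_i(b)$.

\begin{lemma}\label{legendre}
We have $\omega_i(y,\partial_iy)=0$ and $F(b\otimes v_i)=0$ for
$i=1,\dots,6$.
\end{lemma}
\begin{proof}
The Wronskian $(s\wedge s')\otimes v\mapsto s\,\partial_vs'-s'\partial_vs$
is a map
$$\wedge^2H^0(M)\otimes T_0A\longrightarrow H^0(M^2),$$
equivariant for the theta group. The character of $\omega_i$ defines a
descent of $M^2$ to $A/K(M)$. So the corresponding eigenspace of
$H^0(M^2)$ has dimension $32/16=2$. As $\dim T_0A=3$, there is a nonzero
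$v\in b^\perp$ with $\omega_i(y,\partial_vy)=0$. The linear term of this
identity says that $\omega_i(z,v)=0$ for all $z\in b^\perp$. Hence $v$
is proportional to $v_i$.

The cubic term is $\omega_i(z,\partial_iy_3)=b(y_3)$. At $z=v_i$ it reads
$3b(y_3(v_i))=b(y_3(v_i))$, which gives the second assertion.
\end{proof}

\begin{theorem}\label{torelli}
A marked threefold is determined, up to a unique isomorphism, by the
pair $(b,F)$.
\end{theorem}
\begin{proof}
Let $y,y'$ be the germs of two marked threefolds with the same $(b,F)$.
Suppose that they agree in degrees less than an odd number $k\ge3$, and
put $\delta=y_k-y'_k$. The terms of degree $k$ in Lemma \ref{legendre}
give
\begin{equation}\label{linear}
\omega_i(z,\partial_i\delta)=b(\delta),\qquad i=1,\dots,6 .
\end{equation}
Add these equations. By \eqref{fierz} and Euler's formula, the left sides
add up to $2k\,b(\delta)$. So $(2k-6)\,b(\delta)=0$. For $k=3$ we have
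$b(\delta)=0$ by hypothesis. Thus in all cases $\delta$ takes its values
in $b^\perp$.

Fix a volume form on $b^\perp$, and define a polynomial $1$-form $n$ on
$b^\perp$ by $n_z(v)=\det(z,\delta(z),v)$. The restriction of $\omega_i$
to $b^\perp$ is a nonzero multiple of $\det(\,\cdot\,,\,\cdot\,,v_i)$.
So \eqref{linear} says that, for each $z$, the quadratic form
$v\mapsto(\partial_vn)_z(v)$ vanishes at $v_1,\dots,v_6$. Since
$b\in P^\circ$, there is a unique conic through five of these points, and
it is smooth. If $(c_{rs})$ is its matrix, we obtain
$$\frac{\partial n_s}{\partial z_r}+\frac{\partial n_r}{\partial z_s}
=\rho(z)\,c_{rs}$$
for some function $\rho$. This is the conformal Killing equation in
dimension $3$. By Liouville's theorem, its solutions are polynomials of
degree at most $2$. But $n$ is homogeneous of degree $k+1\ge4$. Hence
$n=0$, that is, $\delta=\psi(z)z$ for a form $\psi$ of degree $k-1$.
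After multiplying $y'$ by $1+\psi$, the germs agree in degree $k$ too.

By induction, $y\wedge y'=0$. So the two threefolds give the same
meromorphic map $T^*_bP\dto\check P$. The kernel of $\exp\circ\lambda$
is exactly the group of periods of this map. Indeed, $|M|$ has no fixed
divisor, because a fixed divisor would pass through the base point $0$
or be disjoint from it, and by Lemma \ref{base} both cases require an
even factor, which leaves no isolated base points. A translation of $A$
preserving $g$ therefore lies in $K(M)$ and acts trivially on $|M|$, so
it is zero. This recovers $A$, $g$ and $\lambda$. An automorphism which
preserves $0$ and $\lambda$ is the identity.
\end{proof}

\section{A five-dimensional space of cubics}

The covector $b\otimes v_i(b)$ is a section of $\Omega_P(2)$. Evaluation
at these six sections defines a sheaf and a vector space
$$\CS=\ker\bigl(\Sym^3T_P\longrightarrow\CO_P(6)^{\oplus6}\bigr),
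\qquad H=H^0(P,\CS).$$
Six distinct points, no five of them collinear, impose independent
conditions on plane cubics. By Lemma \ref{six}, the evaluation map is
surjective outside a curve. Hence $\CS$ has rank $4$ and
$c_1(\CS)=40-36=4$.

\begin{proposition}\label{five}
We have $\dim H=5$.
\end{proposition}
\begin{proof}
For $i\neq j$, the function $x_{ij}(b\otimes z)=\omega_j(v_i(b),z)$ is a
section of $T_P$. For $b\in P^\circ$ it is an equation of the line
through $[v_i]$ and $[v_j]$. So the product $x_{12}x_{34}x_{56}$ lies in
$H$, and so do the products attached to the other partitions of the six
indices into pairs. Let $H_0$ be the span of these fifteen sections.

Under the isomorphism $\mathfrak{sl}_4\cong\mathfrak{so}_6$, the $x_{ij}$
become, up to constants, the matrix entries in Klein's basis. Nilpotent
tensors $b\otimes z$ become skew matrices of rank $2$. So the $x_{ij}$
satisfy the Pl\"ucker relations, and $\dim H_0\le5$. The group $K$ acts
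through diagonal sign matrices of determinant one, so it acts trivially
on $H_0$.

The space $H_0$ generates $\CS$ over $P^\circ$. Indeed, it contains
$x_{12}$ times the pencil of conics through the last four points. It also
contains $x_{15}x_{26}x_{34}$ and $x_{14}x_{26}x_{35}$, whose restrictions
to the line $x_{12}=0$ are independent.

It follows that the image of
$\wedge^4H_0\to H^0(\det\CS)=H^0(\CO_P(4))$ is nonzero. It lies in one
eigenspace of $K$ and is stable under the normalizer. By \ref{pheis}, it
is the space of all invariant quartics. Therefore $\dim H_0=5$, and the
five maximal minors of $H_0\otimes\CO_P\to\CS$ have no common zero. The
image of this map is thus a vector bundle $\CS_0$ with a resolution
$$0\to\CO_P(-4)\to H_0\otimes\CO_P\to\CS_0\to0 .$$
Since $c_1(\CS_0)=c_1(\CS)$ and $\CS$ is torsion free, $\CS_0=\CS$. Hence
$H=H_0$.
\end{proof}

\begin{corollary}\label{family}
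There is an open subset $\mathcal U$ of the total space of
$\CS|_{P^\circ}$ which is a fine moduli space of marked threefolds, the
threefold at $(b,F)$ having cubic $F$.
\end{corollary}
\begin{proof}
The stack of abelian threefolds of type $(1,2,2)$ is smooth and separated
of dimension $6$. The choice of an isomorphism as in
Definition \ref{marked}(a), and of one of the $16$ fixed points where
$\iota$ acts on $M$ by $-1$, defines a finite \'etale cover. The remaining
conditions in (b) are open, and $\lambda$ adds one parameter. Marked
threefolds have no automorphisms. So they have a fine moduli space, which
is smooth of pure dimension $7$. By Lemma \ref{legendre} and
Theorem \ref{torelli}, $(b,F)$ is an injective morphism from it to the
total space of $\CS|_{P^\circ}$, which is also smooth of dimension $7$.
By Zariski's main theorem, this is an open embedding.
\end{proof}

Let $\CA\to\mathcal U$ be the universal abelian threefold. For
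$\Phi\in H$ denote by $\CA_\Phi$ its pullback along the section
$b\mapsto\Phi_b$. This is an abelian scheme over an open subset of $P$,
possibly empty. The sixfolds $\CA_\Phi$ are the fibers of a smooth
morphism to $H$. Rescaling $\lambda$ shows that
$\CA_{c\Phi}\cong\CA_\Phi$ for $c\ne0$.

\section{Base loci on a symplectic sixfold}

We begin with a statement that involves only one fibration.

\begin{proposition}\label{one}
Let $X$ be a projective irreducible symplectic sixfold of Picard number
$2$, with a Lagrangian fibration $f:X\to\PP^3$ of class $l$. Let $M$ be a
line bundle of isotropic class $m$ which has type $(1,2,2)$ on a general
fiber $A$.

$(i)$ The base scheme of the complete linear system $|M|_A|$ consists of
$16$ reduced points.

$(ii)$ A birational automorphism of $X$ over $\PP^3$ which preserves $M$
on the generic fiber is biregular and preserves $M$.

$(iii)$ The inversions of Lemma \ref{base} define a biregular
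antisymplectic involution $\iota$ of $X$. The points in $(i)$ sweep out
smooth Lagrangian threefolds, which are components of its fixed locus.
\end{proposition}
\begin{proof}
A polarized abelian variety decomposes uniquely into indecomposable
factors. If the geometric generic fiber had an even factor, then the
maximal one would be proper and monodromy invariant. This would give two
independent invariant classes in $H^2(A,\QQ)$, contrary to \ref{pfib}.
So Lemma \ref{base} gives $(i)$.

An automorphism as in $(ii)$ fixes $l$ and takes $m$ to $m+kl$ for some
$k\in\QQ$. This class is isotropic, so $k=0$. The automorphism thus fixes
an ample class, and is biregular.

By uniqueness, the inversion is defined on the generic fiber, and $(ii)$
applies to it. It acts by $-1$ along the fibers and trivially on the
base, so $\iota^*\sigma=-\sigma$. The fixed locus of an antisymplectic
involution is smooth and Lagrangian.
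\end{proof}

We call the threefolds in $(iii)$ the {\em base components} of $(f,M)$.

For the rest of the section, $X$ is a projective irreducible symplectic
sixfold of Picard number $2$, $X'$ is a model of $X$, and
$$f:X\to B,\qquad g:X'\to B'$$
are Lagrangian fibrations over two copies of $\PP^3$. We put
$L=f^*\CO(1)$ and $M=g^*\CO(1)$, with classes $l$ and $m$. We assume that
$M$ has type $(1,2,2)$ on a general fiber $A$ of $f$. Then
$\int l^3m^3=24$. An effective divisor is nonnegative on $l$ and on $m$,
so its class lies in the cone which they span. The class $m$ is primitive
and extremal in this cone. Hence {\em every member of $|M|$ is reduced
and irreducible}.

\begin{lemma}\label{sym}
The restriction $H^0(X,M)\to H^0(A,M)$ is an isomorphism. The same holds
for $L$ on a general fiber $A'$ of $g$, and $L|_{A'}$ has type $(1,2,2)$.
The involutions attached to $(f,M)$ and $(g,L)$ coincide.
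\end{lemma}
\begin{proof}
Consider $\pi=(f,g):X\dto B\times B'$. At a general point $p$, the space
$\ker df\cap\ker dg$ corresponds under $\sigma$ to the intersection of
the images of $df^*$ and $dg^*$. Viewed in $T^*B$, this intersection is
the projection of the conormal space of $\pi(X)$ at $\pi(p)$. So it
depends only on $\pi(p)$. The general fibers of $g|_A$ are therefore
tangent to constant subspaces of the Lie algebra of $A$, and their
components are translates of abelian subvarieties.

There are countably many abelian subvarieties, so $g|_A$ is invariant
under one of them, whose dimension is that of the fibers. The system
$|M|$ has no fixed divisor on $X$, hence its restriction to a general $A$
has none. Since $M|_A$ is ample, the subvariety is zero. Thus $g|_A$ is
dominant, and the restriction map is injective. Both spaces have
dimension $4$. The same argument applies to $L$ and $A'$.

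It follows that $g\circ\iota=g$. Being antisymplectic, $\iota$ acts on
$A'$ as an inversion, and it acts trivially on $|L|_{A'}|$. Now apply
Lemma \ref{base}$(i)$.
\end{proof}

The two fibrations thus play symmetric roles. Let $Z$ be a base component
of $(f,M)$, and let $E$ be the exceptional divisor of the blowup of $X$
along $Z$. As $Z$ is Lagrangian, $E=\PP(T^*Z)$. Choose Darboux
coordinates with $\sigma=\sum d\xi_j\wedge dx_j$ and $Z=\{\xi=0\}$, and
write $\xi=t\eta$ on the blowup. Then
\begin{equation}\label{contact}
\sigma=dt\wedge\theta+t\,d\theta,\qquad\theta=\sum\eta_j\,dx_j .
\end{equation}
So the standard contact distribution of $\PP(T^*Z)$ is the kernel of
$\sigma$ along $E$. In particular, it depends only on the valuation
defined by $E$.

\begin{proposition}\label{sections}
$(i)$ The valuation of $E$ is also that of the blowup of a base component
$Z'\subset X'$ of $(g,L)$.

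$(ii)$ The maps $Z\to B$ and $Z'\to B'$ are birational.

$(iii)$ One can identify $B$ with $P$ and $B'$ with $\check P$ so that
$\pi$ maps $E$ birationally onto the incidence divisor
$\Gamma\subset P\times\check P$. The induced birational maps
$\PP(T^*P)\dto\Gamma$ and $\PP(T^*\check P)\dto\Gamma$ are the standard
isomorphisms. The identification can be chosen so that $K(M|_A)$ acts as
$K$ for all general fibers $A$.
\end{proposition}
\begin{proof}
The involution $\iota$ fixes $E$ pointwise and is biregular on $X'$. So
the center of $E$ on $X'$ lies in a component $Z'$ of the fixed locus,
which is smooth of codimension $3$. The form $\sigma^3$ vanishes to order
$2$ along $E$, so $E$ has discrepancy $2$ over $X'$. On a smooth variety,
a divisor with center of codimension $c$ has discrepancy at least $c-1$,
with equality only for the blowup of the center. Hence the center is
$Z'$, and $E$ is birational to $\PP(T^*Z')$.

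For general $z\in Z$, the fiber $E_z\cong\PP^2$ is mapped linearly by $g$
onto a plane $\Pi_z\subset B'$. So either $Z'$ dominates $B'$, or $g(Z')$
is a plane. Suppose that it is the plane $u_0=0$, in affine coordinates
$u_0,u_1,u_2$ which we view as functions on $X'$. The function $u_0$ is
$\iota$-invariant and vanishes on $Z'$, so $du_0=0$ along $Z'$. At a
general point of $Z'$ the differentials $du_1,du_2$ are independent on
$TZ'$. Since $Z'$ is Lagrangian, the Hamiltonian vector fields of
$u_1,u_2$ are independent modulo $TZ'$. Their flows preserve $u_0$. They
therefore move $Z'$ through a $5$-dimensional germ on which $u_0=du_0=0$.
This contradicts the reducedness of the members of $|M|$.

Thus $Z'$ dominates $B'$. The image $\pi(E)$ has dimension $5$, so $f$ is
not defined at the generic point of $Z'$. By Lemma \ref{sym}, $Z'$ is a
base component of $(g,L)$. This proves $(i)$.

The plane $E_z$ maps birationally onto a surface $S_z\subset Z'$, which
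maps birationally onto $\Pi_z$. By \eqref{contact}, $E_z$ is Legendrian
in $\PP(T^*Z')$. So it is the conormal lift of $S_z$, and $S_z$
determines $z$. Only finitely many surfaces in $Z'$ dominate a given
plane. Hence the planes $\Pi_z$ form a $3$-dimensional family. By
Bertini's theorem, the preimage of a general plane in $Z'$ is
irreducible, so it equals $S_z$. Thus $Z'\to B'$ has degree one. By
symmetry, so has $Z\to B$.

The general fibers of the divisor $\pi(E)$ over $B$ and over $B'$ are now
planes. So it has bidegree $(1,1)$. Its equation is nondegenerate, because
the $\Pi_z$ form a $3$-dimensional family. This identifies $B$ and $B'$
with dual spaces, and $\pi(E)$ with $\Gamma$. The fiber of $E$ over a
general point of $B'$ is Legendrian in $\PP(T^*B)$ and lies over the
corresponding plane of $B$. It is thus the conormal lift of this plane.
So the map $\PP(T^*B)\dto\Gamma$ is the standard one, and likewise for
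$B'$.

Finally, $(ii)$ applies to all base components. So the $16$ base points
on the generic fiber of $f$ are rational over $\CC(B)$, and so are their
differences, which form the group $K(M)$. By
Proposition \ref{one}$(ii)$, this group acts on $X$ preserving $M$. Its
action on $|M|$ induces that of $K(M|_A)$ for all general $A$. It remains
to choose coordinates in which this action is the standard one.
\end{proof}

Take the section $Z$ as the origin of the fibers, and the isomorphism
given by $\sigma$ as $\lambda$. By Proposition \ref{sections}, the fiber
over a general $b\in P$ becomes a marked threefold with singular member
$b$. Its cubics form a rational section $\Phi$ of $\CS$.

\begin{proposition}\label{regular}
The section $\Phi$ is regular. Thus $\Phi\in H$, and $X$ is birational to
$\CA_\Phi$.
\end{proposition}
\begin{proof}
Let $\CN\subset W\otimes V$ be the cone over $\Gamma$. We view $\Phi$ as
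a rational function on $\CN$, homogeneous of degree $3$. It is a
polynomial on a general cotangent space $T^*_bP$. So no component of its
polar divisor in $\Gamma$ dominates $P$. In the same way, the fibration
$g$ with the section $Z'$ gives a function $\Phi'$ on $\CN$, no pole of
which dominates $\check P$. We claim that $\Phi=\Phi'$.

Choose a general linear form $\mu$ on $W\otimes V$, and consider the
rational function $\pi^*(\tr/\mu)$ on $X$. On the fiber over $b$ it equals
$b(y(z))/\mu(b\otimes y(z))$. So it vanishes to order at least $2$ along
$E$. Its quadratic term, a function on the normal bundle $N_E$, equals
$\Phi/\mu$. Here $N_E$ is identified generically with $\CN$ as follows:
by \eqref{contact}, a normal vector $\nu$ corresponds to the covector on
$P$ whose pullback to $\Gamma$ is $\sigma(\nu,\,\cdot\,)|_E$.

The same quadratic term equals $\Phi'/\mu$, if we use covectors on
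$\check P$ instead. A tensor $b\otimes z$ gives the covector
$\langle db,z\rangle$ on $P$ and the covector $\langle b,dz\rangle$ on
$\check P$, and their pullbacks to $\Gamma$ are opposite. So the two
identifications differ by a sign. As $\Phi/\mu$ is even, the claim
follows.

A prime divisor of $\Gamma$ which dominates neither factor would be a
pullback from both, and there is no such divisor. Hence $\Phi$ has no
poles, and
$$\Phi\in H^0(\Gamma,\CO(3,3))=H^0(P,\Sym^3T_P).$$
It lies in $H$ by Lemma \ref{legendre}. The last assertion follows from
Corollary \ref{family}.
\end{proof}

\section{The deformation type}

\begin{theorem}\label{main}
Let $X$ be an irreducible symplectic sixfold with classes $l,m$ which
both define rational Lagrangian fibrations over $\PP^3$. Assume that $m$
induces a polarization of type $(1,2,2)$ on the general fiber of the
first one. Then $X$ is of type $\OG$.
\end{theorem}
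\begin{proof}
We first reduce to Picard number $2$. Replace $X$ by a model on which the
first fibration is regular, and let $X'$ be a model on which the second
is. The local period maps identify the deformation spaces of $X$ and
$X'$. Let $s$ be a very general point of the locus where $l$ and $m$ stay
of type $(1,1)$. Then $X_s$ and $X'_s$ have Picard number $2$, and they
are projective since $q(l+m)>0$. By \ref{pfib}, they carry fibrations of
classes $l$ and $m$ respectively.

An effective divisor on $X_s$ specializes to one on $X$, so it is
nonnegative on both $l$ and $m$. Hence $X_s$ has no exceptional divisor.
By \ref{pdiv}, $X'_s$ is a model of $X_s$, compatibly with the classes.
We replace $X$ by $X_s$. By Proposition \ref{regular}, $X$ is birational
to $\CA_{\Phi_0}$ for some $\Phi_0\in H$.

Now let $\CY\to S$ be a smooth projective family of manifolds of type
$\OG$, over an irreducible base, whose periods depend on four parameters
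and whose very general member has $\NS\cong U$. By \ref{pog},
Proposition \ref{regular} applies to a model of a very general member.
It therefore applies to the geometric generic fiber. After replacing $S$
by a generically finite cover and shrinking it, we obtain a morphism
$\phi:S\to H$ and a fiberwise birational equivalence between $\CY$ and
the family of the $\CA_{\phi(s)}$.

Birational irreducible symplectic manifolds have isomorphic Hodge
structures on $H^2$. So the periods are locally constant on the preimage
under $\phi$ of each line through $0$ in $H$. Since $\dim H=5$, the
induced map $S\dto\PP(H)=\PP^4$ is dominant. Replacing $S$ by
$S\times\CC^*$ and rescaling $\lambda$, we may assume that $\phi$ itself
is dominant.

Choose a smooth pointed curve $(T,0)$ with a morphism to $H$, taking $0$
to $\Phi_0$, such that $T\setminus\{0\}$ lifts to $S$. The sixfolds
$\CA_\Phi$ form a smooth family over $T$, whose total space is birational
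over $T$ to the pullback of $\CY$. Its special fiber defines a divisorial
valuation, with value one on a local parameter of $T$. Extend the
pullback of $\CY$ to a projective family over $T$. After blowups
supported on the special fiber, this valuation becomes a component of
multiplicity one, birational to $X$. By \ref{pdeg}, $X$ is deformation
equivalent to the fibers of $\CY$.
\end{proof}

\begin{remark}
The proof also describes the general Lagrangian fibration of type $\OG$
with $\NS\cong U$. Every such manifold is birational to some $\CA_\Phi$.
Conversely, for general $[\Phi]\in\PP^4$, the abelian scheme $\CA_\Phi$
is birational to a manifold of type $\OG$.
\end{remark}

\section{Application to the topological type}\label{stop}

We say that {\em the SYZ conjecture holds for the deformations of} a
sixfold $X$ if, on every projective deformation of $X$, every primitive
isotropic movable class defines a rational Lagrangian fibration over
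$\PP^3$, in the sense of \ref{pfib}.

This does not give the two fibrations of Theorem \ref{main} at once. The
difference of the two classes of a hyperbolic pair might be the class of
an exceptional divisor, as it is for Hilbert schemes of K3 surfaces. The
next proposition excludes this, without using the conjecture.

\begin{proposition}\label{nopex}
In the situation of Proposition \ref{one}, assume that $(l,m)$ is a
hyperbolic pair and that $\chi(N)=4\binom{q(N)/2+3}{3}$ for all line
bundles $N$. Then $m-l$ is not the class of a prime divisor.
\end{proposition}
\begin{proof}
Suppose that $D$ is such a divisor. Since \eqref{ruling} is integral, the
class of any exceptional divisor is $\pm(m-l)$, so $D$ is the only one.
Hence $l+m$ is movable, and $h^0(L\otimes M)=16$, where $L=f^*\CO(1)$.

As the Picard number is $2$, the bundle $M$ is $f$-ample. So its higher
direct images vanish, and $\CF=f_*M$ is locally free of rank $4$. We have
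$\chi(\CF(k))=4\binom{k+3}{3}$, whence $c_1(\CF)=0$. An equation $s$ of
$D$ gives a saturated subsheaf $\CO(1)\subset\CF$. The quotient $\CG$ is
torsion free of rank $3$, with
$$c_1(\CG(1))=2,\qquad h^0(\CG(1))\ge16-10=6 .$$
Choose three independent sections of $\CG(1)$ vanishing at a general
point. Their determinant is a quadric with a triple point, so it is
zero. They therefore generate a subsheaf of rank at most $2$. Its
saturation has $c_1\ge1$, since a generically generated torsion free
sheaf with $c_1=0$ has no more independent sections than its rank. Taking
the preimage in $\CF$, we obtain a subsheaf $\CF'$ containing $s$, of
rank $r\le3$, with
\begin{equation}\label{lower}
c_1(\CF')\ge3-r .
\end{equation}

For a base component $Z$, the sections of $\CF$ vanish along $Z$. Their
differentials give a map
$$\gamma:(f^*\CF)|_Z\longrightarrow N_Z^\vee\otimes M\cong T_Z\otimes M .$$
At a general point, its kernel is the line of sections which are singular
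there. In a general fiber, these $16$ lines form an orbit of the theta
group. They span $H^0(A,M)$, so one of them is not contained in $\CF'$.
Thus we can choose $Z$ so that $\gamma$ is generically injective on
$\CF'$. In particular $\gamma(s)\ne0$, and $D$ is smooth at a general
point $p\in Z$. The section $\gamma(s)$ of $T_Z\otimes\CO(D)$ is the
restriction to $Z$ of the characteristic foliation $\ker\sigma|_D$.

The rational curves \eqref{ruling} are leaves of this foliation. Their
degrees with respect to $L$ and $D$ are $1$ and $-2$. Some limit of them
passes through $p$, and its component $C$ through $p$ is the closure of
the leaf at $p$. So $C\subset Z$, and $L\cdot C>0$ because $f|_Z$ is
\'etale at $p$. Hence $L\cdot C=1$, the curve $C$ maps isomorphically
onto a line, and the other components of the limit are vertical. Since
$D$ is $f$-ample, $D\cdot C\le-2$.

Now $\gamma(s)$ is a nonzero section of $T_C\otimes\CO(D)$. So
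$D\cdot C=-2$, and $\gamma(s)$ has no zeros on $C$. Thus $C$ is a compact
leaf of a foliation of $Z$ which is regular along $C$. Its normal bundle
is flat, hence trivial. As $M\cdot C=-1$, we get
$$(T_Z\otimes M)|_C\cong\CO(1)\oplus\CO(-1)\oplus\CO(-1).$$
The map $\wedge^r\gamma$ sends $f^*\det\CF'|_C$ nontrivially to the
$r$-th exterior power of this bundle. Therefore $c_1(\CF')\le2-r$, which
contradicts \eqref{lower}.
\end{proof}

\begin{theorem}\label{top}
Let $Y$ be of type $\OG$, and let $X$ be an irreducible symplectic
manifold with a graded ring isomorphism
$H^*(X,\ZZ)\cong H^*(Y,\ZZ)$ preserving the rational Pontryagin classes.
This holds in particular if $X$ is homeomorphic to $Y$. If the SYZ
conjecture holds for the deformations of $X$, then $X$ is of type $\OG$.
\end{theorem}
\begin{proof}
The remark on homeomorphisms is Novikov's theorem. By the Fujiki
relation, the isomorphism preserves $q$ up to sign. The signature is
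$(3,5)$ on both sides, so it preserves $q$ and the orientation. The Todd
class of a manifold with $c_1=0$ is a polynomial in its Pontryagin
classes. Thus \eqref{numerics} and Lemma \ref{w} hold for $X$.

By the surjectivity of the period map \cite{Hu}, we may assume that
$\NS(X)$ is generated by a hyperbolic pair, with $l+m$ in the positive
cone. Then $X$ is projective. By the integrality of \eqref{ruling}, an
exceptional divisor has class $\pm(m-l)$. Exchanging $l$ and $m$, we may
assume that $l-m$ does not occur. Then $l$ is movable, and after passing
to a model we have a Lagrangian fibration of class $l$.

On a general fiber $A$, the class $m$ is a polarization with $m^3=24$.
Let $w$ be as in Lemma \ref{w}. By \ref{pfib}, $w|_A$ is proportional to
$m^2|_A$, so it equals $m^2/4$. For a polarization of type $(1,1,4)$, the
class $m^2/2$ is primitive in $H^4(A,\ZZ)$. Hence the type is $(1,2,2)$.

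By Proposition \ref{nopex}, there is no exceptional divisor. So $m$ is
movable too, and it defines a second rational Lagrangian fibration.
Theorem \ref{main} now applies.
\end{proof}

\begin{remark}
The conjecture was used only for the two classes $l$ and $m$, on a single
deformation of $X$ of Picard number $2$.
\end{remark}

\end{document}
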